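\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{rem}{Remark}

\DeclareMathOperator{\Tr}{Tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\gr}{\nabla}
\newcommand{\vp}{\varphi}
\newcommand{\nuA}{\nu^{\mathrm{ACF}}}

\begin{document}

\title{Sharp fractional monotonicity formulas from random walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Caffarelli's two-phase parabolic monotonicity formula to the extension problem for the fractional heat operator of every order $s\in(0,1)$. The formula holds for any number of phases, has the optimal exponent, and carries a remainder term whose constant does not depend on the dimension. All cases of equality are found. The remainder term is also obtained for the heat operator itself. On the elliptic side, we prove a fractional Friedland--Hayman inequality. It gives the identity $\nuA=s$, conjectured by Terracini, Verzini and Zilio, for the exponent in the fractional Alt--Caffarelli--Friedman formula. The proofs rest on the fact that the Sparre Andersen--Spitzer identity for half-spaces persists as an inequality for arbitrary sets.
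\end{abstract}

\maketitle

\section{Introduction}

Elliptic and parabolic monotonicity formulas tend to come in pairs. Davey \cite{Dav} gave a common explanation for this by deriving five parabolic theorems as high-dimensional limits of elliptic ones. The present article strengthens one of the five, the two-phase formula of Caffarelli \cite{Caf}. Write $\cI(\tau;u)$ for the Dirichlet energy of $u$ over the time interval $(0,\tau)$, weighted by the heat kernel. The formula says that $\tau^{-2}\,\cI(\tau;u_1)\,\cI(\tau;u_2)$ is non-decreasing whenever $u_1,u_2$ are non-negative subsolutions of the backward heat equation with $u_1u_2=0$. Its elliptic source is the formula of Alt, Caffarelli and Friedman \cite{ACF}, which depends on an eigenvalue inequality of Friedland and Hayman \cite{FH}.

Davey and Smit Vega Garcia carried the limiting technique to variable coefficients in \cite{DS1}. In \cite{DS2} they treated the degenerate operators that extend $(-\partial_t-\Delta)^s$, and obtained a parabolic formula of Alt--Caffarelli--Friedman type for them. For two fractional phases, however, the sharp elliptic input has been missing. Terracini, Verzini and Zilio \cite{TVZ1,TVZ2} proved a two-phase elliptic formula with an exponent $\nuA\in(0,s]$ defined by an optimal partition problem, and conjectured that $\nuA=s$; see \cite[Section 1.1]{TTV}. The best results we know of are those in \cite{TTV}: $\nuA\ge s/2$ in every dimension, $\nuA\ge\max\{s/2,s-1/4\}$ in the plane, and $\nuA\to1$ as $s\to1$. The difficulty is that the partition into hemispheres and the trivial partition both give the value $s$, so the convexity argument used for $s=1$ is not available.

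Our main result, Theorem \ref{Main}, concerns $k\ge2$ non-negative subsolutions of the extension problem whose \emph{traces} are segregated. It shows that
\[
\tau^{-2s(k-1)}\prod_{i=1}^k\cI(\tau;u_i)
\]
is non-decreasing, bounds its growth from below in terms of the geometry of the zero sets, and determines when it is a positive constant. The exponent is optimal for every $s<1$ and every $k$. The case $s=1$, $k=2$ is Caffarelli's theorem with an added remainder term. The elliptic counterpart, Theorem \ref{FFH}, bounds the characteristic exponent of the cone over a set $\omega\subset S^{d-1}$ by
\begin{equation}\label{introFH}
\alpha(\omega)\ge 2s\Big(1-\frac{|\omega|}{|S^{d-1}|}\Big).
\end{equation}
This proves the conjecture for all $s\in(0,1)$ and all $d\ge2$. For $s=1$, inequality \eqref{introFH} is due to Friedland and Hayman, and a remainder term of a different kind for the elliptic formula is due to Allen, Kriventsov and Neumayer \cite{AKN}.

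Both results come from one inequality in Gauss space, Theorem \ref{Gauss}. Thus we work directly in the space that appears in \cite{Dav} as the limit of high-dimensional spheres. Deducing spherical inequalities from Gaussian ones is an idea of Beckner, Kenig and Pipher; see \cite[Chapter 12]{CSa} and \cite{BJ}. What is new is the proof of the Gaussian inequality, which uses no symmetrization. An eigenvalue is the decay rate of the probability that a certain random walk avoids a set. For half-spaces, Sparre Andersen \cite{SA} and Spitzer \cite{Sp} computed such probabilities from the cycles of a random permutation. A dimension count in the free associative algebra shows that their formula is an upper bound for every set. The tools in that count are classical, as is the link between fluctuation theory and factorizations of words; see \cite[Chapter 5]{Lo} and \cite{Re}. Bolotin and Zaporozhets \cite{BZ} have recently used permutation cycles and the associated Poisson process to obtain identities for convex hulls of random walks.

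Section \ref{Comb} contains the counting argument and its consequence for random walks. In Section \ref{Prel} we fix the setting and collect auxiliary facts. The Gaussian inequality is proved in Section \ref{GS}. It is applied to elliptic problems in Section \ref{ES} and to parabolic problems in Section \ref{PS}.

\section{Combinatorial Details}\label{Comb}

The goal of this section is Lemma \ref{Walk}, which bounds the probability that a random walk avoids an arbitrary set. We begin with a deterministic statement.

A \emph{word} is a non-empty string of distinct letters from $[n]=\{1,\dots,n\}$, and $\langle w\rangle$ denotes the set of letters of $w$. An \emph{ordering} is a word of length $n$. Every word counts as one of its own prefixes. We write each cycle of a permutation as a word that starts with its least letter, and we call all such words \emph{cycles}. If a cycle $w$ has length at least two, we cut it just before its second smallest letter and write $w=w'w''$. Both $w'$ and $w''$ are cycles.

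\begin{lemma}\label{Count}
Let $\cB$ be any family of non-empty subsets of $[n]$. The number of orderings that have no prefix $v$ with $\langle v\rangle\in\cB$ is at most the number of permutations of $[n]$ with the following properties:
\begin{enumerate}
\item[(a)] no cycle $w$ has $\langle w\rangle\in\cB$;
\item[(b)] no cycle $w$ of length at least two has both $\langle w'\rangle\in\cB$ and $\langle w''\rangle\in\cB$;
\item[(c)] no two distinct cycles $w_1,w_2$ have $\langle w_1\rangle\cup\langle w_2\rangle\in\cB$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work in the free associative algebra over $\mathbb{Q}$ on the letters $1,\dots,n$. This is the enveloping algebra of the Lie algebra generated by the letters \cite[Chapter 0]{Re}. To each cycle we attach its Lyndon bracket: $P_w=w$ if $w$ is a letter, and otherwise
\[
P_w=P_{w'}P_{w''}-P_{w''}P_{w'}.
\]
Every word in $P_{w''}P_{w'}$ starts with a letter larger than the first letter of $w$. By induction, $P_w$ is therefore $w$ plus a combination of lexicographically larger rearrangements of $w$. Hence the $P_w$ are linearly independent elements of the Lie algebra.

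For each permutation $\pi$, list its cycles $w_1,\dots,w_r$ in some order and put $P_\pi=P_{w_1}\cdots P_{w_r}$. This is a linear combination of orderings. By the Poincar\'e--Birkhoff--Witt theorem, the graded algebra associated with the enveloping algebra is the symmetric algebra of the Lie algebra. There the leading terms of the $P_\pi$ are distinct monomials in the independent elements $P_w$. So the $P_\pi$ are linearly independent, \emph{however the order of the factors is chosen for each $\pi$}.

If $\pi$ violates (a), (b) or (c), list an offending cycle, or pair of cycles, first. Then every ordering that occurs in $P_\pi$ has a prefix $v$ with $\langle v\rangle\in\cB$. In case (b) this holds because every word of $P_w$ begins with a rearrangement of $w'$ or of $w''$. By linear independence, there are at most as many violating permutations as there are orderings with such a prefix. Subtracting both numbers from $n!$ gives the lemma.
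\end{proof}

Now let $z_1,z_2,\dots$ be independent and identically distributed in $\R^d\times(0,\infty)$. Put $Z_n=z_1+\dots+z_n$, and let $\sigma_n$ be the last coordinate of $Z_n$. Fix $p>0$ and define the measures
\[
\rho_n(A)=\E\big[e^{-p\sigma_n};\,Z_n\in A\big],\qquad
\mu=\sum_{n\ge1}\frac{\rho_n}{n},\qquad
\mu_2=\sum_{k,l\ge1}\frac{\rho_k\otimes\rho_l}{(k+l)(k+l-1)}.
\]
With $\theta=\E e^{-p\sigma_1}<1$, the total mass of $\mu$ is $|\mu|=-\log(1-\theta)$.

\begin{lemma}\label{Walk}
Let $\zeta$ be an exponential variable of mean $1/p$, independent of the walk. For a Borel set $B\subset\R^d\times(0,\infty)$, put
\[
Q=\PP\big(Z_n\notin B\text{ for all $n\ge1$ with }\sigma_n\le\zeta\big),\qquad
\Gamma=\{(z',z'')\in B\times B: z'+z''\notin B\}.
\]
Let $\Pi$ be a Poisson point process with intensity $\mu$. Then
\begin{align}
Q&\le\exp\big(-\mu(B)-\mu_2(\Gamma)\big),\label{W1}\\
Q&\le\PP\big(\text{$\Pi$ has no point in $B$ and no two points with sum in $B$}\big).\label{W2}
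\end{align}
\end{lemma}

\begin{proof}
Put $q_0=1$ and $q_n=\E[e^{-p\sigma_n};\,Z_1,\dots,Z_n\notin B]$. Splitting according to the $n$ for which $\sigma_n\le\zeta<\sigma_{n+1}$, where $\sigma_0=0$, gives
\begin{equation}\label{Qsum}
Q=(1-\theta)\sum_{n\ge0}q_n=e^{-|\mu|}\sum_{n\ge0}q_n.
\end{equation}
Apply Lemma \ref{Count} to $\cB=\{A\subset[n]:\sum_{i\in A}z_i\in B\}$, multiply by $e^{-p\sigma_n}$, and take expectations. Since the steps are exchangeable,
\begin{equation}\label{qn}
q_n\le\frac1{n!}\sum_\pi\E\big[e^{-p\sigma_n};\ \pi\text{ satisfies (a), (b), (c)}\big].
\end{equation}
Steps that belong to different cycles are independent, and $e^{-p\sigma_n}$ factors over the cycles. There are $n!/(n_1\cdots n_r)$ ordered lists of cycles of lengths $n_1,\dots,n_r$ that partition $[n]$, and a permutation with $r$ cycles arises from $r!$ lists. If we discard (b) and sum \eqref{qn} over $n$, we therefore get
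\[
\sum_{n\ge0}q_n\le\sum_{r\ge0}\frac1{r!}\,\mu^{\otimes r}\big\{(z^1,\dots,z^r): z^i\notin B\text{ for all }i,\ z^i+z^j\notin B\text{ for }i\ne j\big\}.
\]
Together with \eqref{Qsum}, this is \eqref{W2}.

Next discard (c) instead, so that the remaining conditions concern one cycle at a time. Among the $(n-1)!$ cycles on a given set of $n\ge2$ letters, the length of $w'$ is uniformly distributed on $\{1,\dots,n-1\}$. The average contribution of a cycle of length $n$ is thus
\[
b_n=\rho_n(B^c)-\frac1{n-1}\sum_{k+l=n}(\rho_k\otimes\rho_l)(\Gamma),\qquad b_1=\rho_1(B^c).
\]
The same summation gives $\sum q_n\le\exp(\sum b_n/n)=\exp(\mu(B^c)-\mu_2(\Gamma))$, and \eqref{W1} follows.
\end{proof}

\begin{rem}
In particular $Q\le e^{-\mu(B)}$ for every $B$. When $B$ is cut out by a half-space with the origin on its boundary, equality holds by the identity of Sparre Andersen and Spitzer. The bound $Q\le e^{-\mu(B)}$ uses only (a), and it is enough for the sharp exponents. Conditions (b) and (c) supply the remainder term.
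\end{rem}

\section{Preliminaries}\label{Prel}

Fix $d\ge1$ and $0<s\le1$. If $s<1$, we put $a=1-2s$ and
\[
\X=\{X=(x,y):x\in\R^d,\ y\ge0\},\qquad dm=y^a\,dx\,dy,\qquad L=\Delta_x+\partial_y^2+\frac ay\,\partial_y .
\]
This is the extension operator of \cite{CSi}, whose parabolic use goes back to \cite{NS,ST}. We identify $\R^d$ with the \emph{thin space} $\{y=0\}$ and write $\Tr f$ for the trace of $f$ there. Functions in $C_c^\infty(\X)$ need not vanish on the thin space. If $s=1$, there is no variable $y$: we put $\X=\R^d$, $dm=dx$, $L=\Delta$, $\Tr f=f$, and the thin space is all of $\X$. In both cases $\gr$ is the full gradient in $X$.

Let
\[
G_t(X)=C\,t^{-(d+2-2s)/2}\exp\big(-|X|^2/4t\big),
\]
with $C$ chosen so that $G_t\,dm$ is a probability measure. Then $\partial_tG=LG$, and $y^a\partial_yG$ vanishes at $y=0$. We write $\|\cdot\|$ for the norm of $L^2(G_1\,dm)$ and set
\[
H^1_G=\{f:\|f\|+\|\gr f\|<\infty\},\qquad \cR(f)=\frac{\|\gr f\|^2}{\|f\|^2}.
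\]
We use two standard facts about these weighted Sobolev spaces: $C_c^\infty(\X)$ is dense in $H^1_G$, and $\Tr:H^1_G\to L^2_{loc}(\R^d)$ is continuous. Finally, $\gamma$ denotes the probability measure $(4\pi)^{-d/2}e^{-|x|^2/4}dx$ on $\R^d$.

\begin{defn}
The \emph{model functions} are
\[
1,\qquad h_\ee=\Big(\sqrt{(x\cdot\ee)^2+y^2}+x\cdot\ee\Big)^s\quad(\ee\in S^{d-1}),\qquad y^{2s}.
\]
They are homogeneous of degree $\kappa=0$, $s$ and $2s$, respectively. When $s=1$, we take $h_\ee=2(x\cdot\ee)^+$ and omit the third function.
\end{defn}

\begin{lemma}\label{Model}
A model function $g$ of degree $\kappa$ lies in $H^1_G$ and has $\cR(g)=\kappa/2$. For every non-negative $\vp\in C_c^\infty(\X)$,
\begin{equation}\label{modelEq}
\int\gr g\cdot\gr\vp\,dm\le0,\qquad\int\gr g\cdot\gr(g\vp)\,dm=0.
\end{equation}
\end{lemma}

\begin{proof}
For $s=1$, \eqref{modelEq} is immediate, so let $s<1$. Put $x_1=x\cdot\ee$, use polar coordinates $(x_1,y)=(r\cos\phi,r\sin\phi)$, and let $b=r+x_1$. Then $\Delta b=1/r$, $\partial_yb=y/r$, $|\gr b|^2=2b/r$ and $y^2=b(r-x_1)$. For $h_\ee=b^s$ and $y>0$, it follows that
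\[
Lh_\ee=0,\qquad y^a|\gr h_\ee|^2=\frac{2s^2}{r}\cot^{2s-1}\frac\phi2,\qquad y^a\partial_yh_\ee=\frac{s(r-x_1)^{1-s}}{r}.
\]
Since $|2s-1|<1$, we have $h_\ee\in H^1_G$. Moreover $y^a\partial_yh_\ee\ge0$, while $h_\ee\,y^a\partial_yh_\ee$ is bounded and tends to $0$ as $y\to0$ if $x_1\neq0$. The other two models clearly lie in $H^1_G$, solve $Lg=0$, and behave in the same way near $y=0$. Integrating by parts on $\{y>\varepsilon\}$ and letting $\varepsilon\to0$ gives \eqref{modelEq}.

For any $s$, let $\vp$ tend to $G_1$ in the second relation of \eqref{modelEq}. This yields $\|\gr g\|^2=\frac12\int g\,(X\cdot\gr g)\,G_1\,dm=\frac\kappa2\|g\|^2$.
\end{proof}

The remainder terms are expressed through the following quantity.

\begin{defn}\label{defDefect}
Let $\xi',\xi''$ have law $\gamma$ and let $t',t''$ be uniform on $[1,2]$, all four independent. Put $\xi=(\sqrt{t'}\,\xi'+\sqrt{t''}\,\xi'')/\sqrt{t'+t''}$. For measurable $F\subset\R^d$, define
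\[
\eta(F)=\PP(\xi'\in F,\ \xi''\in F,\ \xi\notin F),\qquad\delta(F)=\eta(F)+\eta(F^c).
\]
\end{defn}

\begin{lemma}\label{Defect}
We have $|\delta(F)-\delta(F')|\le3\gamma(F\triangle F')$. Moreover, $\delta(F)=0$ if and only if, up to a null set, $F$ is $\emptyset$, $\R^d$, or a half-space with the origin on its boundary.
\end{lemma}

\begin{proof}
Given $(t',t'')$, each of $\xi',\xi'',\xi$ has law $\gamma$. This proves the first claim. It also shows, by approximating $1_F$ in $L^1(\gamma)$ with continuous functions $\R^d\to[0,1]$, that the conditional versions of $\eta(F)$ and $\eta(F^c)$ are continuous in $(t',t'')$.

The listed sets clearly have $\delta=0$. Conversely, if $\delta(F)=0$, then both conditional probabilities vanish at $t'=t''$. Let $U$ be the open set of points that have a neighborhood contained in $F$ up to a null set, and define $V$ in the same way from $F^c$. On the event $\{\xi',\xi''\in F\}$, the variable $(\xi'+\xi'')/\sqrt2$ has a continuous density, which vanishes a.e.\ on $F^c$. If $x',x''$ are Lebesgue density points of $F$, this density is positive at $(x'+x'')/\sqrt2$. Hence
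\begin{equation}\label{mid}
(x'+x'')/\sqrt2\in U.
\end{equation}
The same holds for $F^c$ and $V$.

Taking $x'=x''$ shows that $U\cup V$ has full measure, so that $F=U$ and $F^c=V$ up to null sets. It also shows that $\sqrt2\,U\subset U$ and $\sqrt2\,V\subset V$. Since $\sqrt2\,U\cup\sqrt2\,V$ has full measure, $\sqrt2\,F=F$ up to a null set, and therefore $\sqrt2\,U=U$ and $\sqrt2\,V=V$. By \eqref{mid}, the open sets $U$ and $V$ are then midpoint convex, hence convex. If both are non-empty, a hyperplane separates them, and they fill its two sides. Invariance under dilation by $\sqrt2$ places the origin on this hyperplane.
\end{proof}

We now describe the random walk to which Lemma \ref{Walk} will be applied. Let $W_t$ be the diffusion on $\X$ with generator $L$, started at the origin. For $s=1$, this is a Brownian motion $\beta_t$ with generator $\Delta$. For $s<1$, it is $(\beta_t,Y_t)$, where $Y_{t/2}$ is an independent, instantaneously reflecting Bessel process of dimension $2-2s$. The law of $W_t$ is $G_t\,dm$. The rescaled process
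\[
O_r=e^{-r/2}\,W_{e^r},\qquad r\ge0,
\]
is the stationary Ornstein--Uhlenbeck process with generator $L-\frac12X\cdot\gr$. Its Dirichlet form on $L^2(G_1\,dm)$ is the regular form $\|\gr f\|^2$ with domain $H^1_G$.

For $s<1$, the inverse local time of $Y$ at $0$ is a stable subordinator of index $s$ \cite{MO}. Let $\sigma_n$ be its values at the integers, normalized so that $\E e^{-p\sigma_n}=e^{-np^s}$. Then $Y_{\sigma_n}=0$, and $\sigma_n$ has density $n^{-1/s}q(n^{-1/s}t)$, where $q$ is continuous and positive on $(0,\infty)$. For $s=1$, let $\sigma_n$ be the arrival times of a Poisson process of rate one, independent of $\beta$. In both cases $W_{\sigma_n}$ lies in the thin space,
\begin{equation}\label{Zn}
Z_n=(\beta_{\sigma_n},\sigma_n)
\end{equation}
has independent and identically distributed increments, and $1-\E e^{-p\sigma_1}\le p^s$.

\begin{lemma}\label{Renewal}
Let $g_n$ be the density of $\sigma_n$, and put
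\[
M_1(t)=\sum_{n\ge1}\frac{g_n(t)}n,\qquad M_2(t',t'')=\sum_{k,l\ge1}\frac{g_k(t')\,g_l(t'')}{(k+l)(k+l-1)}.
\]
There is $c_0\in(0,1]$, depending only on $s$, such that for all $\ell\ge1$ we have $M_1\ge c_0/\ell$ on $[\ell,2\ell]$ and $M_2\ge c_0/\ell^2$ on $[\ell,2\ell]^2$.
\end{lemma}

\begin{proof}
If $s=1$, summing the series gives $M_1(t)=(1-e^{-t})/t$ and, with $t=t'+t''$, $M_2=(1-(1+t)e^{-t})/t^2$. The bounds follow.

If $s<1$, let $c=2^{-1/s}\min\{q(t):2^{-1/s}\le t\le2\}$. The interval $[\ell^s,2\ell^s]$ contains at least $\ell^s/2$ integers $n$, and each of them has $g_n\ge c/\ell$ on $[\ell,2\ell]$. Keeping only these terms gives $M_1\ge c/(4\ell)$ and $M_2\ge c^2/(64\ell^2)$.
\end{proof}

\section{Eigenvalues in Gauss Space}\label{GS}

In this section we bound a Rayleigh quotient from below by the size of the zero set of the trace. The proof compares two estimates for the probability $Q$ of Lemma \ref{Walk}.

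\begin{thm}\label{Gauss}
There is a constant $c_s>0$, depending only on $s\in(0,1]$, with the following property. If $f\in H^1_G\setminus\{0\}$ and $\Tr f=0$ a.e.\ on a measurable set $F\subset\R^d$, then
\begin{equation}\label{GaussIneq}
\cR(f)\ge s\,\gamma(F)+c_s\,\delta(F).
\end{equation}
Moreover, $\cR(f)=s\,\gamma(\{\Tr f=0\})$ if and only if $f$ is a multiple of a model function.
\end{thm}

\begin{proof}
\emph{Step 1: reductions.} Choose $f_j\in C_c^\infty(\X)$ converging to $f$ in $H^1_G$. Along a subsequence, $\Tr f_j\to\Tr f$ a.e., and $f_j$ converges quasi-everywhere to a quasi-continuous version of $f$ \cite[Theorem 2.1.4]{FOT}. We use the version equal to $\lim f_j$ wherever this limit exists. It vanishes at almost every point of $F$, viewed as a subset of the thin space. By inner regularity of $\gamma$ and Lemma \ref{Defect}, it suffices to prove \eqref{GaussIneq} when $F$ is compact and $f$ vanishes at every point of $F$. Since $\cR(\min\{|f|,n\})\to\cR(f)$ as $n\to\infty$, we may also assume, after scaling, that $0\le f\le1$.

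Let $0<p<1$. We apply Lemma \ref{Walk} to the walk \eqref{Zn}, with $\zeta$ independent of everything else and
\[
B=\{(x,t):t\ge1,\ x/\sqrt t\in F\}.
\]

\emph{Step 2: a lower bound for $Q$.} Let $P_r$ be the semigroup of the process $O$ killed on entering $F$. It is self-adjoint on $L^2(G_1\,dm)$. Its Dirichlet form is $\|\gr\cdot\|^2$, restricted to the elements of $H^1_G$ whose quasi-continuous versions vanish quasi-everywhere on $F$ \cite[Theorem 4.4.2]{FOT}. Our $f$ is such an element. The spectral theorem and Jensen's inequality give
\[
\PP\big(O\text{ avoids $F$ during }[0,r]\big)\ge\langle P_rf,f\rangle\ge\|f\|^2e^{-r\cR(f)}.
\]
Suppose that $O$ avoids $F$ during $[0,\log(1/p)]$ and that $\zeta\le1/p$. Since each $W_{\sigma_n}$ lies in the thin space, no $Z_n$ with $\sigma_n\le\zeta$ belongs to $B$. Therefore
\begin{equation}\label{lower}
Q\ge(1-e^{-1})\,\|f\|^2\,p^{\cR(f)}.
\end{equation}

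\emph{Step 3: an upper bound for $Q$.} Let $\Lambda_t$ be the law of $(\sqrt t\,\xi,t)$, where $\xi$ has law $\gamma$. Because $\beta$ is independent of the $\sigma_n$,
\[
\mu=\int_0^\infty\Lambda_t\,e^{-pt}M_1(t)\,dt,\qquad
\mu_2=\int_0^\infty\!\!\int_0^\infty\Lambda_{t'}\otimes\Lambda_{t''}\,e^{-p(t'+t'')}M_2(t',t'')\,dt'\,dt''.
\]
We have $|\mu|=-\log(1-\E e^{-p\sigma_1})\ge s\log(1/p)$. The number $C_0=\int_0^1M_1\,dt$ is finite because $|\mu|$ is. Since $\Lambda_t(B)=\gamma(F)$ for $t\ge1$,
\begin{equation}\label{muB}
\mu(B)\ge s\,\gamma(F)\log(1/p)-C_0.
\end{equation}

Let $K=\lfloor\log_2(1/p)\rfloor$ and $J_j=[2^j,2^{j+1})$ for $0\le j<K$. On these intervals $e^{-pt}\ge e^{-1}$. The variable $\xi$ of Definition \ref{defDefect} is unchanged when $t'$ and $t''$ are multiplied by a common factor. So by Lemma \ref{Renewal}, each square $J_j\times J_j$ contributes at least $c_0e^{-2}\eta(F)$ to $\mu_2(\Gamma)$. With $c_1=c_0^2/(2e^3)\le c_0e^{-2}$, inequality \eqref{W1} gives
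\begin{equation}\label{upper1}
Q\le\exp\big(-\mu(B)-c_1K\eta(F)\big).
\end{equation}

Next let $\mu^{(j)}$ be the restriction to $B^c$ of the measure $c_0e^{-1}2^{-j}\int_{J_j}\Lambda_t\,dt$. Its mass is at most one, and $\mu\ge\mu|_B+\sum_j\mu^{(j)}$ by Lemma \ref{Renewal}. We may thus realize $\Pi$ so that it contains independent Poisson processes with intensities $\mu|_B,\mu^{(0)},\dots,\mu^{(K-1)}$. The process with intensity $\mu^{(j)}$ consists of exactly two points, whose sum lies in $B$, with probability
\[
\tfrac12\,e^{-|\mu^{(j)}|}\,(c_0e^{-1})^2\,\eta(F^c)\ge c_1\eta(F^c).
\]
Hence \eqref{W2} gives
\begin{equation}\label{upper2}
Q\le e^{-\mu(B)}\big(1-c_1\eta(F^c)\big)^K\le\exp\big(-\mu(B)-c_1K\eta(F^c)\big).
\end{equation}
Take the geometric mean of \eqref{upper1} and \eqref{upper2}, and use \eqref{muB} and $K\ge\log(1/p)-1$. With $c_s=c_1/2$, we obtain
\[
Q\le e^{C_0+1}\,p^{\,s\gamma(F)+c_s\delta(F)}.
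\]
Comparing this with \eqref{lower} as $p\to0$ proves \eqref{GaussIneq}.

\emph{Step 4: equality.} The traces of the three models vanish on sets of $\gamma$-measure $0$, $\frac12$ and $1$, so the models give equality by Lemma \ref{Model}.

Conversely, let $F=\{\Tr f=0\}$ and suppose that $\cR(f)=s\gamma(F)$. Then $\delta(F)=0$. If $s=1$, the set $F$ cannot have full measure, since $f\ne0$. By Lemma \ref{Defect}, there is thus a model $g$ with $F=\{\Tr g=0\}$ up to a null set. The quadratic form $\|\gr v\|^2-s\gamma(F)\|v\|^2$ is non-negative on $\{v\in H^1_G:\Tr v=0\text{ a.e.\ on }F\}$. Its zero set $\mathcal N$ is therefore a linear space. This space contains $f$ and $g$, and it is closed under $v\mapsto|v|$.

Let $\Omega=\{y>0\}$ if $s<1$, and $\Omega=\{g>0\}$ if $s=1$. Every $v\in\mathcal N$ vanishes $m$-a.e.\ outside the connected open set $\Omega$, and in $\Omega$ it solves the Euler--Lagrange equation
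\[
Lv-\tfrac12X\cdot\gr v+s\gamma(F)v=0.
\]
By the strong maximum principle for $|v|$, a non-zero $v\in\mathcal N$ has no zero in $\Omega$. Choosing $c$ so that $f-cg$ vanishes at one point of $\Omega$, we conclude that $f=cg$.
\end{proof}

\section{Elliptic Free Boundary Problems}\label{ES}

In this section $d\ge2$ and $s<1$. We use Theorem \ref{Gauss} to solve the optimal partition problem of \cite{TVZ1,TVZ2}.

Let $S^d_+$ be the upper unit half-sphere. For a measurable set $\omega\subset S^{d-1}=\partial S^d_+$, the \emph{characteristic exponent} $\alpha(\omega)\ge0$ is defined by
\begin{equation}\label{alphaDef}
\alpha(\omega)\big(\alpha(\omega)+d-2s\big)=\inf_v\frac{\int_{S^d_+}|\gr_{S^d}v|^2\,y^a\,dS}{\int_{S^d_+}v^2\,y^a\,dS}.
\end{equation}
The infimum is over non-zero $v\in H^1(S^d_+;y^a\,dS)$ whose trace vanishes a.e.\ on $S^{d-1}\setminus\omega$. Set
\[
\nuA=\inf\Big\{\frac{\alpha(\omega_1)+\alpha(\omega_2)}2:\ \omega_1,\omega_2\subset S^{d-1}\text{ open and disjoint}\Big\}.
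\]
This number is the exponent in the following formula, where $B_r^+=\{X\in\X:|X|<r\}$.

\begin{thm}[\cite{TVZ1}, Section 2.2]\label{TVZ}
Let $v_1,v_2\in H^1(B_R^+;dm)$ be continuous, with $v_1v_2=0$ on the thin space and $v_1(0)=v_2(0)=0$. Assume that $\int\gr v_i\cdot\gr(v_i\vp)\,dm\le0$ for every non-negative $\vp\in C_c^\infty(B_R^+)$. Then
\[
\frac1{r^{4\nuA}}\prod_{i=1}^2\int_{B_r^+}|\gr v_i|^2\,|X|^{2s-d}\,dm
\]
is non-decreasing for $r\in(0,R)$.
\end{thm}

The next theorem shows that the power of $r$ here is $4s$. We write $C_\omega$ for the cone in $\R^d$ spanned by $\omega$.

\begin{thm}\label{FFH}
For every measurable $\omega\subset S^{d-1}$,
\begin{equation}\label{FFHineq}
\alpha(\omega)\ge2s\Big(1-\frac{|\omega|}{|S^{d-1}|}\Big)+2c_s\,\delta(C_\omega).
\end{equation}
If $k\ge2$ and $\omega_1,\dots,\omega_k$ are pairwise disjoint, then
\begin{equation}\label{kPart}
\alpha(\omega_1)+\dots+\alpha(\omega_k)\ge2s(k-1).
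\end{equation}
Equality holds in \eqref{kPart} if and only if, up to null sets, either one of the sets is $S^{d-1}$ or two of them are complementary hemispheres. In particular, $\nuA=s$.
\end{thm}

\begin{proof}
Let $v$ be admissible in \eqref{alphaDef}, with quotient $\lambda$. For $\alpha\ge0$, put $f(X)=|X|^\alpha v(X/|X|)$. Since $d-2s>0$, the integral $A=\int_0^\infty r^{2\alpha+d-1-2s}e^{-r^2/4}\,dr$ is finite, and an integration by parts gives
\[
\int_0^\infty r^{2\alpha+d+1-2s}e^{-r^2/4}\,dr=2(2\alpha+d-2s)A.
\]
In polar coordinates we find that $f\in H^1_G$ and
\begin{equation}\label{polar}
\cR(f)=\frac{\alpha^2+\lambda}{2(2\alpha+d-2s)}.
\end{equation}
Choose $\alpha$ with $\alpha(\alpha+d-2s)=\lambda$, so that $\cR(f)=\alpha/2$. The trace of $f$ vanishes a.e.\ on $F=\R^d\setminus C_\omega$, which has $\gamma(F)=1-|\omega|/|S^{d-1}|$ and $\delta(F)=\delta(C_\omega)$. Applying Theorem \ref{Gauss} and taking the infimum over $v$ gives \eqref{FFHineq}. Summing over the $\omega_i$ gives \eqref{kPart}.

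If equality holds in \eqref{kPart}, then the $\omega_i$ cover almost all of the sphere and every $\delta(C_{\omega_i})$ vanishes. Lemma \ref{Defect} leaves only the two stated configurations. Conversely, by \eqref{polar} and Lemma \ref{Model}, a model of degree $\kappa$ has quotient $\kappa(\kappa+d-2s)$ on $S^d_+$. The whole sphere, a hemisphere and the empty set therefore have exponents at most $0$, $s$ and $2s$, and both configurations give equality.
\end{proof}

\begin{rem}
For open $\omega$, one may instead require that $v$ vanish quasi-everywhere on $S^{d-1}\setminus\omega$. This can only increase $\alpha(\omega)$, and the models remain admissible. So $\nuA=s$ under that convention as well.
\end{rem}

\section{Parabolic Free Boundary Problems}\label{PS}

We return to $d\ge1$ and $0<s\le1$. As in \cite{Dav}, we work with the backward operator on a time interval $(0,T)$. Theorem \ref{Gauss} will be applied on each time slice, so no differentiability in time has to be assumed.

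\begin{defn}
For a function $u$ on $\X\times(0,T)$, put
\[
\cH(t;u)=\int_\X u^2\,G_t\,dm,\qquad\cD(t;u)=\int_\X|\gr u|^2\,G_t\,dm,\qquad\cI(\tau;u)=\int_0^\tau\cD(t;u)\,dt.
\]
We call $u$ a \emph{subsolution} if $u\ge0$, if $\cH,\cD\in L^1_{loc}(0,T)$, and if
\begin{equation}\label{sub}
\iint\big(\gr u\cdot\gr\vp+u\,\partial_t\vp\big)\,dm\,dt\le0
\end{equation}
for every non-negative $\vp\in C_c^\infty(\X\times(0,T))$. Its rescaled zero sets are
\[
F_t(u)=\{x\in\R^d:(\Tr u)(\sqrt t\,x,t)=0\}.
\]
\end{defn}

Condition \eqref{sub} is the weak form of $Lu+\partial_tu\ge0$, together with $\lim_{y\to0}y^a\partial_yu\ge0$ when $s<1$. If $u$ is the extension of its trace in the sense of \cite{NS,ST}, the boundary condition reads $(-\partial_t-\Delta)^s\Tr u\le0$. By Lemma \ref{Model}, the model functions are time-independent subsolutions.

\begin{lemma}\label{Energy}
Let $u$ be a subsolution.
\begin{enumerate}
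\item[(i)] For a.e.\ $t$ we have $2\cI(t;u)\le\cH(t;u)$. In particular, $\cI$ is finite.
\item[(ii)] Suppose that $u(\cdot,t)$ is a multiple of some model function for a.e.\ $t\in(0,\tau_0)$. Then $u$ is non-decreasing in $t$ on that interval. If also $\cH=2\cI$ a.e.\ there, then $u$ is independent of $t$ there.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\vp\in C_c^\infty(\X\times(0,T))$, define
\[
\Theta(\vp)=-\iint\Big(\gr u\cdot\gr(u\vp)+\tfrac12u^2\,\partial_t\vp\Big)\,dm\,dt.
\]
Let $\vp\ge0$, and let $u_\varepsilon$ be a mollification of $u$ in time. For small $\varepsilon$ it satisfies \eqref{sub} near the support of $\vp$, and by density we may test with $u_\varepsilon\vp$. Integrating by parts in $t$ and letting $\varepsilon\to0$ gives $\Theta(\vp)\ge0$. Thus $\Theta$ is a non-negative measure.

Take $\vp=\psi(t)\chi_R(X)G_t(X)$. Here $0\le\psi\in C_c^\infty(0,T)$, and $\chi_R=\chi(\cdot/R)$ for a radially non-increasing cutoff $\chi$ equal to $1$ on the unit ball. Since $\partial_tG=LG$ and $G$ has no flux through $\{y=0\}$, an integration by parts gives
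\[
\Theta(\vp)=-\iint\chi_R\Big(\psi|\gr u|^2+\tfrac12\psi'u^2\Big)G\,dm\,dt+\iint\psi\,\gr\chi_R\cdot\Big(\tfrac12u^2\gr G-uG\gr u\Big)\,dm\,dt.
\]
For $R\ge1$, the function $(1+|X|)|\gr\chi_R|$ is uniformly bounded and is supported in $\{|X|\ge R\}$. The last integral therefore tends to zero as $R\to\infty$, and
\begin{equation}\label{Theta}
0\le\int\psi\,G\,d\Theta=-\int_0^T\Big(\psi\cD+\tfrac12\psi'\cH\Big)\,dt.
\end{equation}
So $\cH'\ge2\cD$ in the sense of distributions. Since $\cH\ge0$, we get $\cH(t)\ge2\int_\varepsilon^t\cD$ for a.e.\ $\varepsilon<t$, and (i) follows.

In the situation of (ii), the first term in $\Theta$ vanishes on almost every slice by \eqref{modelEq}. Hence $\frac12\partial_t(u^2)=\Theta\ge0$ on $\X\times(0,\tau_0)$. If also $\cH=2\cI$, then \eqref{Theta} shows that $\Theta=0$ there.
\end{proof}

We first obtain a growth estimate for a single phase with an arbitrary zero set.

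\begin{thm}\label{One}
If $u$ is a subsolution and $0<\tau_1<\tau_2<T$, then
\[
\cI(\tau_2;u)\ge\cI(\tau_1;u)\,\exp\Big(2\int_{\tau_1}^{\tau_2}\big[s\,\gamma(F_t(u))+c_s\,\delta(F_t(u))\big]\frac{dt}t\Big).
\]
\end{thm}

\begin{proof}
The integrand is measurable by Fubini's theorem. We may assume that $\cI(\tau_1)>0$. For a.e.\ $t>\tau_1$, the function $f_t(X)=u(\sqrt t\,X,t)$ lies in $H^1_G$, with $\|f_t\|^2=\cH(t)\ge2\cI(t)>0$ and $\|\gr f_t\|^2=t\cD(t)$. The zero set of its trace is $F_t(u)$. By Lemma \ref{Energy} and Theorem \ref{Gauss},
\begin{equation}\label{chain}
\frac{t\,\cI'(t)}{\cI(t)}=\cR(f_t)\,\frac{\cH(t)}{\cI(t)}\ge2\cR(f_t)\ge2s\,\gamma(F_t(u))+2c_s\,\delta(F_t(u)).
\end{equation}
Since $\log\cI$ is absolutely continuous on $[\tau_1,\tau_2]$, the result follows by integration.
\end{proof}

Traces that vanish on all of $\R^d$, or on a fixed half-space, correspond to the one-phase elliptic formulas of \cite[Section 2.1]{TVZ1}; compare also \cite[Section 8]{DS2}. Because the leading term in Theorem \ref{One} is linear in the measure of the zero set, it can be summed over any number of phases. This gives our main result.

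\begin{thm}\label{Main}
Let $0<s\le1$ and $k\ge2$. Let $u_1,\dots,u_k$ be subsolutions with $\Tr u_i\,\Tr u_j=0$ a.e.\ for $i\ne j$, and define
\[
\Phi(\tau)=\frac1{\tau^{2s(k-1)}}\prod_{i=1}^k\int_0^\tau\!\!\int_\X|\gr u_i|^2\,G_t\,dm\,dt.
\]
Then $\Phi$ is finite and non-decreasing. More precisely, for $0<\tau_1<\tau_2<T$,
\begin{equation}\label{mainIneq}
\Phi(\tau_2)\ge\Phi(\tau_1)\,\exp\Big(2c_s\sum_{i=1}^k\int_{\tau_1}^{\tau_2}\delta(F_t(u_i))\,\frac{dt}t\Big),
\end{equation}
where $c_s>0$ depends only on $s$. The function $\Phi$ is a positive constant on an interval $(0,\tau_0)$ if and only if, on that interval and after relabeling,
\begin{equation}\label{extremal}
u_1=b_1h_\ee,\qquad u_2=b_2h_{-\ee},\qquad u_i=b_i\,y^{2s}\quad(3\le i\le k)
\end{equation}
for a unit vector $\ee$ and constants $b_i>0$. When $s=1$, this can happen only for $k=2$.
\end{thm}

\begin{proof}
For a.e.\ $t$, the complements of the sets $F_t(u_i)$ are pairwise disjoint up to null sets. Hence
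\begin{equation}\label{cover}
\sum_{i=1}^k\gamma(F_t(u_i))\ge k-1.
\end{equation}
Multiplying the $k$ inequalities of Theorem \ref{One} gives \eqref{mainIneq}.

For a model $g$ of degree $\kappa>0$, scaling shows that $\cI(\tau;g)$ is a positive multiple of $\tau^\kappa$. The degrees in \eqref{extremal} add up to $2s(k-1)$, so $\Phi$ is a positive constant for these functions.

Conversely, suppose that $\Phi$ is a positive constant on $(0,\tau_0)$. Then every $\cI(t;u_i)$ is positive there, and $\sum_it\,\cI'(t;u_i)/\cI(t;u_i)=2s(k-1)$ a.e. So for a.e.\ $t\in(0,\tau_0)$, equality holds in \eqref{cover} and throughout \eqref{chain} for each $i$, with $\delta(F_t(u_i))=0$. By Theorem \ref{Gauss}, almost every slice $u_i(\cdot,t)$ is a multiple of a model function. By Lemma \ref{Energy}(ii), $u_i$ is non-decreasing in $t$.

Since $\cI(\varepsilon;u_i)>0$ for every $\varepsilon\in(0,\tau_0)$, each interval $(0,\varepsilon)$ contains a set of times of positive measure at which the slice is non-constant, and hence unbounded. By monotonicity in $t$, almost every slice is unbounded. Thus $\cR(f_t)>0$ in \eqref{chain}, and equality there forces $\cH(t;u_i)=2\cI(t;u_i)$. Lemma \ref{Energy}(ii) now shows that $u_i$ is a fixed positive multiple of a non-constant model.

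Each $\gamma(F_t(u_i))$ is therefore $\frac12$ or $1$. Equality in \eqref{cover} means that the value $\frac12$ occurs exactly twice, and the two half-spaces are opposite because the traces are segregated. This is \eqref{extremal}.
\end{proof}

\begin{rem}
The functions \eqref{extremal} show that the exponent $2s(k-1)$ cannot be increased when $s<1$, or when $s=1$ and $k=2$. In the latter case, every non-negative $u\in H^{1,2}(\R^d\times(0,T))$ with $\Delta u+\partial_tu\ge0$ is a subsolution in our sense. So Theorem \ref{Main} contains the two-phase theorem of \cite{Caf} as stated in \cite[Section 6]{Dav}, and sharpens it by the exponential factor in \eqref{mainIneq}. We do not claim that the value of $c_s$ is optimal.
\end{rem}

A Liouville theorem follows. Its threshold is sharp in the same cases, again by \eqref{extremal}.

\begin{cor}
In Theorem \ref{Main}, let $T=\infty$ and suppose that $u_i\le C(1+|X|+\sqrt t)^{\kappa_i}$, where $\kappa_i\ge0$ and $\sum_i\kappa_i<2s(k-1)$. Then $\gr u_i\equiv0$ for some $i$.
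\end{cor}

\begin{proof}
By Lemma \ref{Energy}(i), $\cI(\tau;u_i)\le C'\tau^{\kappa_i}$ for $\tau\ge1$, so $\Phi(\tau)\to0$ as $\tau\to\infty$. Since $\Phi$ is non-decreasing, $\Phi\equiv0$. Hence one of the functions $\cI(\cdot\,;u_i)$ vanishes at arbitrarily large times, and so vanishes identically.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKN} M. Allen, D. Kriventsov and R. Neumayer, \emph{Sharp quantitative Faber--Krahn inequalities and the Alt--Caffarelli--Friedman monotonicity formula}, arXiv:2107.03505.

\bibitem{ACF} H. W. Alt, L. A. Caffarelli and A. Friedman, \emph{Variational problems with two phases and their free boundaries}, Trans. Amer. Math. Soc. 282 (1984).

\bibitem{BJ} T. Beck and D. Jerison, \emph{The Friedland--Hayman inequality and Caffarelli's contraction theorem}, arXiv:2102.00571.

\bibitem{BZ} A. Bolotin and D. Zaporozhets, \emph{Absorption probabilities of random walks without symmetry or general position}, arXiv:2610.33216.

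\bibitem{Caf} L. A. Caffarelli, \emph{A monotonicity formula for heat functions in disjoint domains}, in Boundary Value Problems for Partial Differential Equations and Applications, Masson, 1993.

\bibitem{CSa} L. Caffarelli and S. Salsa, \emph{A Geometric Approach to Free Boundary Problems}, Amer. Math. Soc., 2005.

\bibitem{CSi} L. Caffarelli and L. Silvestre, \emph{An extension problem related to the fractional Laplacian}, Comm. Partial Differential Equations 32 (2007).

\bibitem{Dav} B. Davey, \emph{Parabolic theory as a high-dimensional limit of elliptic theory}, arXiv:1411.1333.

\bibitem{DS1} B. Davey and M. Smit Vega Garcia, \emph{Variable-coefficient parabolic theory as a high-dimensional limit of elliptic theory}, arXiv:2304.10731.

\bibitem{DS2} B. Davey and M. Smit Vega Garcia, \emph{Fractional parabolic theory as a high-dimensional limit of fractional elliptic theory}, arXiv:2503.13757.

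\bibitem{FH} S. Friedland and W. K. Hayman, \emph{Eigenvalue inequalities for the Dirichlet problem on spheres and the growth of subharmonic functions}, Comment. Math. Helv. 51 (1976).

\bibitem{FOT} M. Fukushima, Y. Oshima and M. Takeda, \emph{Dirichlet Forms and Symmetric Markov Processes}, 2nd ed., de Gruyter, 2011.

\bibitem{Lo} M. Lothaire, \emph{Combinatorics on Words}, Cambridge Univ. Press, 1997.

\bibitem{MO} S. A. Molchanov and E. Ostrovskii, \emph{Symmetric stable processes as traces of degenerate diffusion processes}, Theory Probab. Appl. 14 (1969).

\bibitem{NS} K. Nystr\"om and O. Sande, \emph{Extension properties and boundary estimates for a fractional heat operator}, Nonlinear Anal. 140 (2016).

\bibitem{Re} C. Reutenauer, \emph{Free Lie Algebras}, Oxford Univ. Press, 1993.

\bibitem{SA} E. Sparre Andersen, \emph{On the fluctuations of sums of random variables II}, Math. Scand. 2 (1954).

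\bibitem{Sp} F. Spitzer, \emph{A combinatorial lemma and its application to probability theory}, Trans. Amer. Math. Soc. 82 (1956).

\bibitem{ST} P. R. Stinga and J. L. Torrea, \emph{Regularity theory and extension problem for fractional nonlocal parabolic equations and the master equation}, SIAM J. Math. Anal. 49 (2017).

\bibitem{TTV} S. Terracini, G. Tortone and S. Vita, \emph{On $s$-harmonic functions on cones}, arXiv:1705.03717.

\bibitem{TVZ1} S. Terracini, G. Verzini and A. Zilio, \emph{Uniform H\"older regularity with small exponent in competition-fractional diffusion systems}, arXiv:1303.6079.

\bibitem{TVZ2} S. Terracini, G. Verzini and A. Zilio, \emph{Uniform H\"older bounds for strongly competing systems involving the square root of the Laplacian}, arXiv:1211.6087.

\end{thebibliography}

\end{document}
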